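# The all-or-none law for the FitzHugh–Nagumo axon: ignition, annihilation and kilohertz stimulation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the analogue of the Fife–McLeod theorem for the excitable FitzHugh–Nagumo system with slow recovery. A localized superthreshold stimulus of arbitrary size and shape produces exactly two action potentials: the solution converges, uniformly on the line and exponentially in time, to a pair of diverging fast pulses. A subthreshold stimulus decays to rest. We also prove that colliding fast pulses annihilate. As an application, we find the exact amplitude above which a burst of temporal interference stimulation can fire the axon.

## 1. Introduction and results

Consider, for $x\in\mathbb R$ and $\varepsilon,\gamma>0$,

$$u_t=u_{xx}+f(u)-w+I(x,t),\qquad w_t=\varepsilon g(u,w),\tag{1}$$

where $f(u)=u-u^3/3$ and $g(u,w)=u+\beta-\gamma w$. We take $I=0$ except in Theorem 3. We assume that the medium is excitable:

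**(H)** There is exactly one constant equilibrium $(u_r,w_r)$, and $-\sqrt3<u_r<-1$.

This includes FitzHugh's values $\beta=0.7$, $\gamma=0.8$. After rescaling, it is the system with nonlinearity $u(1-u)(u-a)$, $0<a<1/2$, and a single equilibrium.

### Previous results

For small $\varepsilon$, (1) has a *fast pulse* $(u,w)=P_\varepsilon(x-c_\varepsilon t)$, which models the action potential [Ca, Ha, La, JKL]. It is stable under small perturbations [Jo, Ya]. Perturbation theory also describes two stable pulses while they remain far apart [SW, Wr].

Much less is known for large data, because (1) does not preserve order.

- For the scalar equation ($\varepsilon=0$), large data converge to diverging fronts [FM], and the threshold is sharp [DM].
- For the system, Rauch and Smoller [RS] proved global bounds and criteria for decay. Terman [Te] showed, for a piecewise linear nonlinearity, that large data send a level set to infinity.
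- The limit $\varepsilon\to0$ has been studied on times of order $1/\varepsilon$ [SS]. Annihilation has been studied in a limiting free boundary problem [CNW].

For two-frequency kilohertz forcing (temporal interference), Cerpa, Courdurier, Hernández, Medina and Paduro [CCHMP] derived a partially averaged system and justified it near rest for small amplitudes. Their motivating question was how stimulation generates traveling action potentials. Later work treats oscillating boundary data [RC], propagation failure [CP], and activation of a neuron without spatial extent [PCS].

To our knowledge, neither the convergence of large localized data to pulses nor the annihilation of pulses has been proved for (1).

### New results

Freezing $w=q$ gives

$$U_t=U_{xx}+f(U)-q.\tag{N$_q$}$$

For $|q|<2/3$ let $h_-(q)<h_0(q)<h_+(q)$ be the roots of $f=q$. Then $w_r\in(-2/3,0)$ and $u_r=h_-(w_r)$.

Let $U_0$ be continuous with $U_0(\pm\infty)=u_r$, and let $U$ solve $(\mathrm N_{w_r})$ with datum $U_0$. Call $U_0$ *subthreshold* if $U\to u_r$ uniformly, and *superthreshold* if $U\to h_+(w_r)$ locally uniformly. Initial data for (1) are always bounded and uniformly continuous.

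**Theorem 1 (all or none).** Let $U_0$ be subthreshold or superthreshold. There is $\delta>0$ with the following property. Suppose that $\varepsilon\le\delta$, that $w(\cdot,0)\in C^1_b$, and that
$$\|u(\cdot,0)-U_0\|_\infty+\|w(\cdot,0)-w_r\|_\infty\le\delta .$$

(i) If $U_0$ is subthreshold, then $\|(u,w)(\cdot,t)-(u_r,w_r)\|_\infty\le Ce^{-\delta\varepsilon t}$.

(ii) If $U_0$ is superthreshold, then
$$\sup_{\pm x\ge0}\big|(u,w)(x,t)-P_\varepsilon(|x|-c_\varepsilon t-x_\pm)\big|\le Ce^{-\delta\varepsilon t}.$$

The constants $C$ and $x_\pm$ depend on the solution.

For example, let $U_0=u_r+\lambda\phi$ with $\phi\ge0$ continuous, nonzero and compactly supported. By [DM] there is $\lambda^*\in(0,\infty]$ such that (i) applies for every $0<\lambda<\lambda^*$ and (ii) for every $\lambda>\lambda^*$.

Normalize $P_\varepsilon$ so that $0$ is the rightmost point where its first component equals $-1$.

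**Theorem 2 (annihilation).** There is $\delta>0$ with the following property. If $\varepsilon\le\delta$, $h\ge1/\delta$ and
$$\sup_x|(u,w)(x,0)-P_\varepsilon(h-|x|)|\le\delta,$$
then $(u,w)\to(u_r,w_r)$ uniformly on $\mathbb R$, exponentially in time.

Now let $A,B\in C_b^2(\mathbb R)$ vanish at $\pm\infty$. Let $\chi\in C^1$ satisfy $0\le\chi\le1$, with $\chi=1$ on $[0,T-1]$ and $\chi=0$ on $[T,\infty)$. Put
$$I=\partial_tJ,\qquad J=\chi(t)\big[A(x/d)\sin\omega t+B(x/d)\sin(\omega+\eta)t\big].$$
This is the forcing of [CCHMP], switched off in a charge-balanced way. The parameter $d$ scales the distance to the electrodes. Define
$$E=\max_x\,(|A|+|B|),\qquad E_*=\sqrt{2-2\,(3|w_r|/2)^{2/3}} .$$
For FitzHugh's values, $E_*\approx0.29$.

**Theorem 3 (temporal interference).** Start (1) from rest.

(a) Let $E\le E_*$, and fix any $d,\eta,T,\chi$. If $\varepsilon$ and $1/\omega$ are small, conclusion (i) holds.

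(b) Let $E>E_*$. Fix $\eta>0$ small, then $T\ge1+2\pi/\eta$ and $\chi$, then $d$ large. If $\varepsilon$ and $1/\omega$ are small, conclusion (ii) holds.

In particular, two sources that each fail to fire the axon can together produce exactly two action potentials. The burst length here is independent of $\varepsilon$. We do not treat repetitive firing under permanent stimulation, or diffusion in $w$.

The proof has two main parts. A Liouville theorem identifies a moving interface from information ahead of it only, which lets us follow fronts and backs for all time (Section 3). We then show that the linearized flow aligns $(u_x,w_x)$ with $(u_t,w_t)$, which forces convergence to a traveling wave (Section 4). Stability of the pulse is not assumed.

## 2. Tools

### Notation

We have $h_-<-1<h_0<1<h_+$, and we extend these functions continuously to $|q|=2/3$.

For $-2/3<q<0$, equation $(\mathrm N_q)$ has a *front* $\Phi_q(x-c(q)t)$. Here $\Phi_q$ is a logistic function decreasing from $h_+(q)>\sqrt3$ to $h_-(q)$, normalized by $\Phi_q(0)=-1$. For $0<q<2/3$ there is a *back* $\Phi_q=-\Phi_{-q}$. In both cases
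$$c(q)=\sqrt{3/2}\,|h_0(q)|<3/2 .$$
Thus $c'(q)>0$ for $q>0$. Write $\Phi=\Phi_{w_r}$ and $c_*=c(w_r)=c(-w_r)$. The symmetry $(U,q)\mapsto(-U,-q)$ turns statements about fronts into statements about backs, and we use it without comment.

By (H), $g(u,f(u))$ has the sign of $u-u_r$. Hence the solution of
$$W'=g(h_+(W),W),\qquad W(0)=w_r,$$
increases. It reaches $-w_r$ at a time $D$ and $2/3$ at a time $S>D$. On the lower branch, solutions of $q'=g(h_-(q),q)$ starting in $[w_r,2/3]$ decrease to $w_r$.

Fix $k>0$ with $1+2k\le\min(3/2,|u_r|)$.

Large rectangles are invariant for (1) [RS]. So $|u|,|w|\le M$ and $|w_t|\le C\varepsilon$, with constants independent of $\varepsilon\le1$. Parabolic estimates for the equations of $u$ and $u_t$ give uniform Hölder bounds on $u_x$ and $u_t$ for $t\ge1$.

### Quoted results

In (F1)–(F3), $-2/3<q<0$.

**(F1)** [FM] Let $U$ solve $(\mathrm N_q)$ with $|U(\cdot,0)|\le M$.

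(a) If $\liminf_{x\to-\infty}U(x,0)>h_0>\limsup_{x\to\infty}U(x,0)$, then $U$ converges uniformly to a translate of the front.

(b) If $\limsup_{|x|\to\infty}U(x,0)<h_0$ and $U(\cdot,0)\ge h_0+b$ on an interval of length $L(b,M,q)$, where $b>0$, then $U-\Phi_q(|x|-c(q)t-x_\pm)\to0$ uniformly on $\pm x\ge0$ for some $x_\pm$.

In [FM] the data lie in $[h_-,h_+]$. Bounded solutions enter any neighborhood of this interval in finite time, after which the same barriers apply.

**(F2)** [BH] A solution of $(\mathrm N_q)$ on $\mathbb R^2$ lying between two translates of the front is a translate of the front.

**(F3)** [He, §5.4] The linearization at the front has $0$ as a simple eigenvalue, and the rest of its spectrum lies in $\operatorname{Re}\lambda\le-\mu<0$. Consequently, a solution of $\varphi_t=\varphi_{xx}+f'(\Phi_q(x-c(q)t))\varphi$ for $t\le0$ with $|\varphi|\le C(1+|t|)$ is a constant multiple of $\Phi_q'(x-c(q)t)$.

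**(F4)** [AW, hair-trigger effect] A solution of $z_t=z_{xx}+z^2-z^3/3$ with $0\le z\le3$ and $z\not\equiv0$ tends to $3$ locally uniformly.

**(F5)** [La, JKL; see also Jo] Let $\Gamma$ be the loop in $(u,u',w)$-space formed by the front at $w=w_r$, the back at $w=-w_r$, and the arcs $\{(h_\pm(q),0,q):|q|\le|w_r|\}$. For small $\varepsilon$, $P_\varepsilon$ is, up to translation, the only traveling wave homoclinic to rest whose orbit and speed lie in fixed small neighborhoods of $\Gamma$ and $c_*$.

We use (F5) only to name the limit in Theorem 1.

### Estimates on the stable branches

A *cylinder* is a set $Q=[x_0-R,x_0+R]\times[t_0,t_0+T]$ with $2\le R\le\infty$. Its *top point* is $(x_0,t_0+T)$.

**Lemma 1.** Let $(\varphi,\psi)$ be a bounded solution in $Q$ of
$$\varphi_t=\varphi_{xx}-p(x,t)\varphi-\psi+F,\qquad\psi_t=\varepsilon(\varphi-\gamma\psi),\qquad 0<\kappa\le p\le1/\kappa .$$
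Let $K=\sup_Q|\varphi|$ and $K_0=\sup|\psi(\cdot,t_0)|$. For $\varepsilon\le\varepsilon_0$, at the top point,
$$|\varphi|+|\psi|\le C\Big[e^{-\nu\varepsilon T}(K_0+\sqrt\varepsilon K)+(e^{-\nu T}+e^{-\nu R})K+\sup_Q|F|\Big].$$
The positive constants $\varepsilon_0,\nu,C$ depend only on $\kappa$ and $\gamma$.

*Proof.* Take $x_0=t_0=0$. Put $\mu=\sqrt\kappa/2$, $\zeta=(e^{-\mu|x|}-e^{-\mu R})_+$ and $H=e^{-\mu R/2}K+\sup|F|$. With $L^2$ norms,
$$\int\zeta^2\varphi\varphi_{xx}\le\int\zeta_x^2\varphi^2\le\tfrac\kappa2\|\zeta\varphi\|^2+CH^2 .$$
Therefore
$$\tfrac12\tfrac d{dt}\|\zeta\varphi\|^2\le-\tfrac\kappa4\|\zeta\varphi\|^2-\int\zeta^2\varphi\psi+CH^2,\qquad \tfrac12\tfrac d{dt}\|\zeta\psi\|^2=\varepsilon\int\zeta^2\varphi\psi-\varepsilon\gamma\|\zeta\psi\|^2 .$$
The cross terms cancel in $\varepsilon\|\zeta\varphi\|^2+\|\zeta\psi\|^2$. For $\varepsilon\gamma\le\kappa/16$ we obtain
$$\|\zeta\psi\|\le CG(t),\qquad G(t)=e^{-\varepsilon\gamma t}(K_0+\sqrt\varepsilon K)+H .$$
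The first inequality then gives $\|\zeta\varphi\|\le C[G(t)+e^{-\kappa t/8}K]$. The interior estimate for the heat equation with forcing in $L^\infty_tL^2_x$ gives the same bound for $|\varphi(0,t)|$; for $t\le1$ that bound is trivial. Finally, integrate the equation for $\psi$ at $x=0$. ∎

**Lemma 2.** Let $(u,w)$ solve (1) with $\pm u\ge1$ in $Q$. Let $q'=g(h_\pm(q),q)$ on $[0,\varepsilon T]$, with $|h_\pm(q)|\ge1+\kappa$. Then, at the top point,
$$|u-h_\pm(q(\varepsilon T))|+|w-q(\varepsilon T)|\le C\Big[\sup_{|x-x_0|\le R}|w(x,t_0)-q(0)|+\sqrt\varepsilon+e^{-\nu T}+e^{-\nu R}\Big].$$

*Proof.* Let $\bar u=h_\pm(q(\varepsilon(t-t_0)))$. Apply Lemma 1 to $(u-\bar u,w-q)$. Here $F=-\bar u_t=O(\varepsilon)$ and $p=(u^2+u\bar u+\bar u^2)/3-1\ge\kappa$. ∎

### Spreading and rigidity

**Lemma 3.** Let $-2/3<q<0$ and $0<c_1<c(q)$. There are $L_0,T_0,R_0$, independent of $\varepsilon$, with the following property. Suppose that $u(\cdot,t)\ge1$ on $[x-L_0,x+L_0]$, that $s\ge T_0$ and $|y-x|\le c_1s$, and that $w\le q$ within distance $R_0$ of the segment from $(x,t)$ to $(y,t+s)$. Then $u(\cdot,t+s)\ge3/2$ on $[y-L_0,y+L_0]$.

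*Proof.* By subdividing the segment we may assume $s\le2T_0$ and $(x,t)=(0,0)$. Let $V$ solve $(\mathrm N_q)$ with a datum in $[-M,1]$ that equals $1$ on $[1-L_0,L_0-1]$ and $-M$ outside $[-L_0,L_0]$.

Choose $L_0$ and then $T_0$ large. By (F1b), $V(x',s)\ge1.6$ for $s\ge T_0$ and $|x'|\le L_0+c_1s$. If $w\le q$ on $[-R,R]\times[0,s]$, the maximum principle gives $V-u\le Ce^{Cs-R}\cosh x'$ there. Choose $R$, and then $R_0$, large. ∎

The next lemma assumes nothing behind the interface. This point of view goes back to the variational work of Gallay and Risler [GR]. Our proof uses a steepness argument in the spirit of [DGM].

**Lemma 4.** Let $-2/3<q<0$ and $c_0>0$. Let $U$ be a bounded solution of $(\mathrm N_q)$ on $\mathbb R^2$ with $U\le-1$ on $\{t\le0,\ x\ge c_0t+x_0\}$. Then either $U\equiv h_-(q)$ or $U$ is a translate of the front.

*Proof.* Comparison with spatially constant solutions gives $h_-\le U\le h_+$. Put $z=U-h_-$ and $F(z)=f(h_-+z)-q$. Assume $z\not\equiv0$, so that $z>0$. Let $\lambda(c)$ be the positive root of $\lambda^2-c\lambda+F'(0)=0$. It increases with $c$.

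*Decay ahead.* We have $z\to0$ uniformly as $x-c_0t\to\infty$ with $t\le0$. Indeed, any limit of the corresponding translates satisfies $U\le-1<h_0$ for all $t\le0$, and so equals $h_-$.

Fix $0<\lambda<\lambda(c_0)$, and choose $\kappa\in(0,-F'(0))$ with $\kappa\ge\lambda^2-c_0\lambda$. Where $x-c_0t$ is large, $F(z)\le-\kappa z$. Compare $z$ there with $Ce^{-\lambda(x-c_0t)}+Ce^{-\kappa(t-s)}$ and let $s\to-\infty$. This gives
$$z\le C_\lambda e^{-\lambda(x-c_0t)}\qquad(t\le0).\tag{2}$$

*A slower comparison wave.* Consider the solution of $H''+c_1H'+F(H)=0$ that is positive near $+\infty$ and decays like $e^{-\lambda(c_1)\xi}$. For $c_1=0$ it is the ground state, which has a nondegenerate maximum in $(h_0-h_-,h_+-h_-)$. Fix $c_1\in(0,c_0)$ so small that, coming from the right, $H$ rises to a first maximum $H_m=H(\xi_m)$ in this interval.

The energy $H'^2/2+\int_0^HF$ decreases in $\xi$ and vanishes at $+\infty$. Hence $\int_0^{H_m}F>0$. To the left of $\xi_m$ it follows that $H'^2/2\ge\int_H^{H_m}F>0$ as long as $H\ge0$. So $H$ reaches zero with positive slope. Translate that zero to $\xi=0$.

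*Steepness.* For $y\in\mathbb R$, $\xi\ge0$ and $t\le0$, let
$$e(\xi,t)=z(\xi+c_1t+y,t)-H(\xi).$$
Then $e(0,t)>0$. By (2) with $\lambda>\lambda(c_1)$, we have $e<0$ for large $\xi$, uniformly in $t\le0$. As $t\to-\infty$, (2) and interior estimates show that $e$ is strictly decreasing on a fixed interval $[0,\xi_1]$ and negative beyond it. So $e(\cdot,t)$ has exactly one zero for $t\ll0$.

The number of zeros does not increase [An]. Thus, for all $t\le0$, $e(\xi',t)>0$ implies $e(\cdot,t)>0$ on $[0,\xi']$. Since $y$ is arbitrary, for each $b>0$ there is $L(b)$ such that
$$z(x',t)\ge b\quad\Longrightarrow\quad z(x,t)\ge H_m\ \text{ for all }x\le x'-L(b).$$

*Conclusion.* Fix $0<b<h_0-h_-$. For $s\le0$ let $x(s)$ be the rightmost point where $z(\cdot,s)=b$; it exists by the last implication and (2). Then $U(x(s)+\cdot,s)$ lies between two fixed data satisfying (F1a). Hence, as $s\to-\infty$, $U$ lies within $o(1)$ of the range between the two fronts $\Phi_q(x-x(s)-c(q)(t-s)\pm C)$.

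Since $h_-<U(0,0)<h_+$, the quantity $x(s)-c(q)s$ stays bounded. So $U$ lies between two translates of the front, and (F2) applies. ∎

## 3. The shape of the solution for all time

Suppose that Theorem 1 fails for some $U_0$. Then for each $n$ there is a solution that satisfies the hypotheses, but not the conclusion, with $\delta=1/n$. We show that the conclusion does hold for large $n$.

We omit the index $n$ from $u,w,\varepsilon$. Limits, $o(1)$ and the word "bounded" refer to $n\to\infty$, and we pass to subsequences freely. A statement proved along every sequence of points in a set holds uniformly on that set. A *local limit at* $(x_n,t_n)$ is a locally uniform limit of $(u,w)(x_n+\cdot,t_n+\cdot)$. If $t_n\to\infty$, the convergence of $u$ is in $C^1_{\rm loc}$.

By Gronwall's inequality, $(u,w)\to(U,w_r)$ uniformly on $\mathbb R\times[0,T]$ for every $T$.

**The subthreshold case.** Choose $t_0$ such that $U\le-1-k$ for $t\ge t_0$. As long as $u\le-1$, Lemma 2 with $R=\infty$ gives $|u-u_r|\le Ce^{-\nu(t-t_0)}+o(1)$. Together with the convergence on bounded time intervals, this keeps $u\le-1-k/2$ for all $t\ge t_0$. Lemma 1, applied to $(u-u_r,w-w_r)$ with $F=0$, now gives (i).

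From here on, $U_0$ is superthreshold. We describe the right-moving interfaces. Their left-moving counterparts, marked by a superscript $-$, are treated in the same way.

### Step 1. The front

Let
$$X(t)=\sup\{x:\ u(x,s)\ge-1\text{ for some }s\le t\}.$$
By (F1b) and parabolic estimates, $U$ approaches a pair of diverging fronts in $C^1$. So there is $j_0$ such that, for each fixed integer $j\ge j_0$ and large $n$, $X(j)$ is finite and
$$c_*/2\le X(j+1)-X(j)\le2.\tag{3}$$
We claim that for large $n$, (3) holds for all $j\ge j_0$. Otherwise, let $j=j_n\to\infty$ be the first failure.

Fix $R$. At time $j-CR$ we have $X\le X(j)-2R$. So for $x\ge X(j)-R$ we have $u\le-1$ on $[x-R,x+R]\times[0,j-CR]$. Lemma 2 with $q\equiv w_r$ gives $|w(x,j)-w_r|\le Ce^{-\nu R}+o(1)$. Since $R$ is arbitrary, $w\to w_r$ uniformly on each set $\{x\ge X(j)-R,\ |t-j|\le R\}$. Lemma 2 also shows that the local limit at $(x_n,j)$ is the rest state whenever $x_n-X(j)\to\infty$.

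The local limit at $(X(j),j)$ solves $(\mathrm N_{w_r})$. It is at most $-1$ on $\{t\le0,\ x\ge c_*(t+1)/2\}$, and it is at least $-1$ at a point of $\{0\}\times[-1,0]$. By Lemma 4 it is a front. The definition of $X$ fixes the translation, so it is $\Phi(x-c_*t)$. Hence $X(j+1)-X(j)\to c_*$, a contradiction.

The same argument now applies to every sequence $t_n\to\infty$. For each $R$,
$$(u,w)(X(t_n)+x,t_n+t)\to(\Phi(x-c_*t),w_r)\quad\text{uniformly for }x\ge-R,\ |t|\le R.\tag{4}$$
In particular, for a large fixed $t_0$ and large $n$, $X$ is $C^1$ on $[t_0,\infty)$ with $c_*/2\le X'\le2$. Moreover $X'(t_n)\to c_*$ whenever $t_n\to\infty$.

### Step 2. The plateau

Fix $L$ with $\Phi(-L)>3/2$ and $\Phi(L)<-1-k$. Put
$$\mathcal P=\{t\ge t_0,\ X^-(t)+L\le x\le X(t)-L\}=\{t\ge\tau(x)\}.$$
The function $\tau$ is Lipschitz uniformly in $n$, and $\varepsilon\tau(x)=\varepsilon|x|/c_*+o(1)$ when $\varepsilon x$ is bounded. The *age* of a point of $\mathcal P$ is $\alpha(x,t)=\varepsilon(t-\tau(x))$.

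For $t_0$ large, (4) and the convergence to $U$ on bounded time intervals give:

**(P)** If $t_n-\tau(x_n)\ge0$ is bounded, then $\liminf u(x_n,t_n)>1$, and $w-W(\alpha(x_n,t_n))\to0$ locally uniformly about $(x_n,t_n)$.

**Lemma 5.** Let $(x_n,t_n)\in\mathcal P$ have ages tending to $\alpha<S$. Suppose that for every $R$ there is $R'\ge0$ such that, for large $n$,
$$u\ge1\quad\text{on }\mathcal P\cap\{|x-x_n|\le R,\ t<t_n-R'\}.$$

(a) Then $w\to W(\alpha)$ locally uniformly about $(x_n,t_n)$.

(b) If $R'=0$ works for every $R$, then $\liminf u(x_n,t_n)>1$. If also $t_n-\tau(x_n)\to\infty$, then $u(x_n,t_n)\to h_+(W(\alpha))$.

*Proof.* If $t_n-\tau(x_n)$ is bounded, this is (P). Otherwise apply Lemma 2 on
$$[x_n-R,x_n+R]\times[\tau(x_n)+CR,\ t_n-R']\subset\mathcal P.$$
Property (P) controls $w$ on the base, and $w$ changes by $O(\varepsilon)$ in bounded time. Let $n\to\infty$ and then $R\to\infty$. The same argument applies to bounded shifts of $x_n$. ∎

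### Step 3. Birth of the back

For each $s<S$ and large $n$, we have $u>1$ on $\mathcal P\cap\{\varepsilon t\le s\}$. Indeed, an earliest point with $u\le1$ would contradict Lemma 5(b). Lemma 5(a) and $|w_t|\le C\varepsilon$ then give
$$|w-2/3|\le C(|\varepsilon x|+|\varepsilon t-S|)+o(1)\tag{5}$$
for $(\varepsilon x,\varepsilon t)$ near $(0,S)$.

Fix $q_1\in(-w_r,2/3)$ and $c_1\in(c_*,c(q_1))$. Fix $\rho>0$ so small that $w\ge q_1$ on
$$\mathcal B=\{|\varepsilon x|\le3\rho,\ |\varepsilon t-S|\le3\rho\}\subset\mathcal P.$$
Step 5 imposes one more smallness condition on $\rho$.

Choose $b\in(0,1)$ with $g(1-b,2/3)>0$. We claim that there are points with
$$(\varepsilon x_n,\varepsilon t_n)\to(0,S),\qquad u(x_n,t_n)\le1-b.$$
If not, then along a subsequence $u>1-b$ and $g\ge g_0>0$ on some box $|\varepsilon x|,|\varepsilon t-S|\le2\rho'$. By (5), $w\ge2/3+g_0\rho'-o(1)$ locally about $(0,(S+\rho')/\varepsilon)$. Since $f(u)\le2/3$ there, a limit of translates of $u$ is a bounded function on $\mathbb R^2$ with $U_t\le U_{xx}-g_0\rho'$. This is impossible by the maximum principle.

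The local limit $U$ at $(x_n,t_n)$ solves $(\mathrm N_{2/3})$ on $\mathbb R^2$, so $-2\le U\le1$. The function $z=1-U\not\equiv0$ satisfies the equation in (F4). Hence, a bounded time later, $u\le-1$ on an interval as long as Lemma 3 requires. That lemma gives, for large $n$,
$$u\le-3/2\quad\text{for }(\varepsilon x,\varepsilon t)\text{ in any fixed compact subset of }\{(y,s):|y|<c_1(s-S),\ s<S+2\rho\}.\tag{6}$$

Choose $a\in(D,S)$ with $c_*(S+\rho/2-a)<c_1\rho/2$, and let
$$\Omega=\mathcal P\cap\{x\ge0,\ x\ge c_*(t-a/\varepsilon)\}.$$
By (6), $u\le1$ somewhere in $\Omega$ by the time $(S+\rho/2)/\varepsilon$. Let $s_n$ be the first time at which this happens, and let $y_n$ be the rightmost such point at time $s_n$. Then $\varepsilon s_n\ge S-o(1)$, so $\varepsilon y_n$ is bounded away from zero. The age of $(y_n,s_n)$ is at most $a+o(1)$.

By Lemma 5(b), $(y_n,s_n)$ stays at bounded distance from the line $x=c_*(t-a/\varepsilon)$. Therefore its age tends to $a$, and $\varepsilon y_n\le c_1\rho/2$.

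### Step 4. Motion of the back

Let
$$Y(t)=\sup\{x:\ (x,s)\in\mathcal P,\ u(x,s)\le1\text{ for some }s\le t\},\qquad \ell(t)=\varepsilon(X(t)-Y(t))/c_* .$$
By Step 3, $Y(s_n)=y_n$ and $\ell(s_n)\to a$. Also $Y(t)\le y_n-c_*(s_n-t)$ when $s_n-t\ge0$ is bounded.

Fix $a_1<D$ with $W(a_1)>0$, fix $a_2\in(a,S)$, and put $c_0=c(W(a_1))/2$. We claim that for large $n$ and all $t\in s_n+\mathbb N_0$,
$$\ell(t)\in[a_1,a_2],\qquad c_0\le Y(t+1)-Y(t)\le2.\tag{7}$$

Suppose that (7) holds before $t_n\in s_n+\mathbb N_0$ and that $\ell(t_n)\to\alpha\in[a_1,a_2]$. The age of $(Y(t_n),t_n)$ tends to $\alpha$, because $X'\to c_*$. Moreover $Y(t)\le Y(t_n)-c_0(t_n-t-1)$ for bounded $t_n-t\ge0$.

By Lemma 5(a), the local limit at $(Y(t_n),t_n)$ solves $(\mathrm N_q)$ with $q=W(\alpha)\in(0,2/3)$. It is at least $1$ on $\{t\le0,\ x\ge c_0(t+1)\}$, and at most $1$ at a point of $\{0\}\times[-1,0]$. By Lemma 4 and the definition of $Y$, it is the back $\Phi_q(x-c(q)t)$.

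Next, $u>1$ on $\mathcal P\cap\{x\ge Y(t_n)+3,\ t\le t_n+1\}$. An earliest exception at bounded distance from $Y(t_n)$ would contradict the local limit. One at unbounded distance would contradict Lemma 5(b). Hence $Y(t_n+1)-Y(t_n)\to c(q)$, and
$$\ell(t_n+1)-\ell(t_n)=\varepsilon\Big[1-\frac{c(W(\ell(t_n)))}{c_*}+o(1)\Big].\tag{8}$$
The function $1-c(W(\ell))/c_*$ is positive on $[a_1,D)$ and negative on $(D,a_2]$. So $\ell$ cannot leave $[a_1,a_2]$, and (7) has no first failure.

It follows that $Y$ is $C^1$ on $[s_n,\infty)$ and that every local limit along $Y$ is the back with $q=\lim W(\ell)$. By (8), $\ell(t_n)\to D$ whenever $\varepsilon t_n\to\infty$.

### Step 5. Recovery

**Lemma 6.** There is $\rho_0>0$, depending only on $\beta,\gamma,k,M$, with the following property. Let $\sigma=\sigma_n:\mathbb R\to[0,\infty)$ be uniformly Lipschitz. Suppose that whenever $t_n-\sigma(x_n)\ge0$ is bounded,

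- $\limsup u(x_n,t_n)\le-1-2k$, and
- $|w-q_n|\le\rho_0+o(1)$ locally uniformly about $(x_n,t_n)$, for some constants $q_n\in[w_r,2/3]$.

Then $u\le-1-k$ on $\{t\ge\sigma(x)\}$ for large $n$.

*Proof.* Otherwise choose a point $(x_n,t_n)$ of this region with $u>-1-k$, with $t_n$ close to the infimum of such times. By uniform continuity and the hypothesis, $u\le-1$ at all earlier points of the region. Also $t_n-\sigma(x_n)\to\infty$.

Apply Lemma 2 on $[x_n-R,x_n+R]\times[\sigma(x_n)+CR,t_n]$. Since $h_-\le u_r$ on $[w_r,2/3]$, we get
$$u(x_n,t_n)\le u_r+C(\rho_0+e^{-\nu R})+o(1).$$
This is less than $-1-k$ if $\rho_0$ is small and $R$ is large. ∎

Let $t_1=(S+\rho)/\varepsilon$. Choose $L'\ge L$ with $\Phi_q(-L')<-3/2$ for $q\in[W(a_1),W(a_2)]$. Define $\sigma$ by
$$\{t\ge\sigma(x)\}=\{t\ge t_1,\ Y^-(t)+L'\le x\le Y(t)-L'\}.$$
We check the hypotheses of Lemma 6, say for $x_n\ge0$. If $Y(t_n)-x_n$ is bounded, they follow from Step 4.

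Otherwise $t_n-t_1$ is bounded. Then $\varepsilon Y(t_n)\le c_1\rho/2+2\rho+o(1)<3\rho$, so the point lies in $\mathcal B$. For small $\rho$, (5) gives the condition on $w$. If $\varepsilon x_n\le3c_1\rho/4$, then $u\le-3/2$ by (6). If $\varepsilon x_n>3c_1\rho/4$, then $Y(s)=x_n+L'+L_0$ at some time $s>s_n$ with $t_n-s\to\infty$. At that time $u\le-1$ on $[x_n-L_0,x_n+L_0]$. Lemma 3, along the vertical segment in $\mathcal B$, gives $u(x_n,t_n)\le-3/2$.

So Lemma 6 applies. Collecting Steps 1–5, we have proved the following.

**Proposition 7.** Uniformly for $t\ge n/(2\varepsilon)$:

(a) $X'$, $Y'$, $X/t$ and $Y/t$ tend to $c_*$, and $\varepsilon(X-Y)\to c_*D$.

(b) The local limits along $X$ and $Y$ are $(\Phi(x-c_*t),w_r)$ and $(-\Phi(x-c_*t),-w_r)$.

(c) For large $n$, $|u|\ge1+k$ at distance at least $L'$ from $X(t),Y(t),X^-(t),Y^-(t)$.

(d) Between $Y$ and $X$, at unbounded distance from both, $(u,w)-(h_+(W(\alpha)),W(\alpha))\to0$, where $\alpha=\varepsilon(X(t)-x)/c_*$.

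The mirror statements hold on the left.

## 4. Convergence to the pulse

Proposition 7 has errors that are small with $\varepsilon$ but need not decay in time. We now remove them.

For a constant $\theta$, the pair
$$Z[\theta]=(\varphi[\theta],\psi[\theta])=(\partial_x+\theta\partial_t)(u,w)$$
solves the linearized system
$$\varphi_t=\varphi_{xx}+f'(u)\varphi-\psi,\qquad\psi_t=\varepsilon(\varphi-\gamma\psi).\tag{9}$$
Since $w(\cdot,0)\in C_b^1$, we have $|Z[\theta]|\le C_n$ for $t\ge1$ and bounded $\theta$. Constants written $C_n$ may depend on $n$; those written $C$ do not.

Put $\theta_1=1/X'$ and $\theta_2=1/Y'$. As $X$ and $Y$ are level curves of $u$,
$$\varphi[\theta](X(t),t)=(\theta-\theta_1(t))\,u_t,\qquad\varphi[\theta](Y(t),t)=(\theta-\theta_2(t))\,u_t .\tag{10}$$
At these points $|u_t|$ is bounded away from zero.

In this section $R=\varepsilon^{-1/4}$. For $t\ge n/\varepsilon$ let
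$$J_1(t)=[Y(t)+R,\infty),\qquad J_2(t)=[0,X(t)-R],\qquad N(t)=\sum_{i=1}^2\ \sup_{x\in J_i(t)}|Z[\theta_i(t)](x,t)| .$$

**Proposition 8.** For large $n$, $N(t)\le C_ne^{-\varepsilon t/n}$.

*Proof.* Call $(x,t)$ *remote* if $x\ge0$ and $x$ is at distance at least $R$ from $X(t)$ and $Y(t)$. The function $u_t$ solves $(u_t)_t=(u_t)_{xx}+f'(u)u_t-\varepsilon g$. By Proposition 7(c), $f'(u)\le-k$ on the cylinder of radius and height $R/10$ below a remote point. The maximum principle there gives
$$|u_t|+|w_t|\le C\varepsilon\quad\text{at remote points.}\tag{11}$$

We also have, for $t\le t'\le t+1$,
$$\varepsilon|\theta_1(t)-\theta_2(t)|\le CN(t),\qquad|\theta_i(t')-\theta_i(t)|\le CN(t)+C_ne^{-c_*t/2}.\tag{12}$$
For the first bound, evaluate $\psi[\theta_1]-\psi[\theta_2]=(\theta_1-\theta_2)\varepsilon g$ midway between $Y$ and $X$, where $g$ is bounded below by a positive constant. For the second, Duhamel's formula for (9) gives
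$$|Z(x,t')|\le C\sup_ye^{-|x-y|}|Z(y,t)|.$$
Apply this to $Z[\theta_i(t)]$ at the $i$-th interface and use (10). At time $t$ this solution is at most $N(t)$ on $J_i(t)$. It is at most $CN(t)/\varepsilon$ on the rest of $[0,\infty)$, which is at distance of order $1/\varepsilon$. It is at most $C_n$ on $(-\infty,0)$.

Suppose that $e^{\varepsilon t/n}N(t)$ is unbounded for infinitely many $n$. For each such $n$ there are arbitrarily large $t_n$ such that $N_n=N(t_n)$ satisfies
$$N_n\ge e^{-\varepsilon t_n/n},\qquad N(t)\le2eN_n\ \text{ on }\ I_n=[t_n-n/\varepsilon,\ t_n].$$
Take $t_n\ge2n/\varepsilon$ so large that $C_ne^{-b\varepsilon t_n}=o(N_n)$ for every fixed $b>0$. By (11) and (12), for $s,t\in I_n$ and $x\in J_i(t)$,
$$|Z[\theta_i(s)](x,t)|\le\begin{cases}C(1+|t-s|)N_n&\text{always,}\\ C(1+\varepsilon|t-s|)N_n&\text{if }(x,t)\text{ is remote.}\end{cases}\tag{13}$$

Call a sequence of times $s\le t_n$ *late* if $\varepsilon(t_n-s)$ is bounded. We show that $N(s)=o(N_n)$ for every late $s$, working from right to left. For $s=t_n$ this is a contradiction. Unless stated otherwise, cylinders have radius $R$ and top point $(x,s)$.

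**(a) Ahead of the front.** Let $x\ge X(s)+2R$. The cylinder of height $\Lambda/\varepsilon$ consists of remote points. Lemma 1 and (13) give
$$|Z[\theta_1(s)](x,s)|\le C(1+\Lambda)(e^{-\nu\Lambda}+o(1))N_n .$$
Since $\Lambda$ is arbitrary, the left side is $o(N_n)$.

**(b) The front.** Let $x\ge X(s)-5R$. At the time $s'=s-CR$ we have $x\ge X(s')+2R$, so $\psi[\theta_1(s')](x,s')=o(N_n)$ by (a). Replacing $\theta_1(s')$ by $\theta_1(s)$ changes this by $O(\varepsilon R)N_n$. By (9) and (13), passing from time $s'$ to time $s$ changes it by $O(\varepsilon R^2)N_n$. Hence $\psi[\theta_1(s)](x,s)=o(N_n)$.

Translate $(X(s),s)$ to the origin. By (13) and parabolic compactness, $\varphi[\theta_1(s)]/N_n$ converges locally on $\{t\le0\}$ to a solution as in (F3). The limit vanishes at the origin by (10), so it is zero.

If instead we center at points with $|x-X(s)|\le4R$ and $|x-X(s)|\to\infty$, the limit solves $\varphi_t=\varphi_{xx}-p\varphi$ with $p\ge k$. It grows at most linearly as $t\to-\infty$, so it is again zero. Therefore
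$$Z[\theta_1(s)](\cdot,s)=o(N_n)\quad\text{on }[X(s)-4R,\infty).$$
By (10), we also get $\theta_1(s)-\theta_1(s-r)=o(N_n)$ for $0\le r\le1$. Summing these increments gives
$$\varepsilon|\theta_1(s)-\theta_1(s')|=o(N_n)\quad\text{for all late }s,s'.\tag{14}$$

**(c) The plateau.** Let $Y(s)+2R\le x\le X(s)-4R$. Define $s'$ by $X(s')=x+2R$. Then $s'$ is late and $s-s'\ge R$. The cylinder with base at time $s'$ consists of remote points.

Apply Lemma 1 to $Z[\theta_1(s')]$. We have $K_0=o(N_n)$ by (b) and $K=O(N_n)$ by (13), so its value at $(x,s)$ is $o(N_n)$. By (11) and (14) we may replace $\theta_1(s')$ by $\theta_1(s)$. Thus
$$Z[\theta_1(s)](\cdot,s)=o(N_n)\quad\text{on }[Y(s)+2R,\infty).\tag{15}$$

**(d) The back.** Let
$$\Delta(s)=\varepsilon(\theta_2(s)-\theta_1(s))/N_n,\qquad g_*=g(h_+(-w_r),-w_r)>0 .$$
By (12), $\Delta$ is bounded on $I_n$.

Let $|x-Y(s)|\le5R$. At the time $s'=s-CR$ we have $x\ge Y(s')+2R$, and $g=g_*+o(1)$ there by Proposition 7(d). Use (15) and the identity $\psi[\theta]-\psi[\theta']=(\theta-\theta')\varepsilon g$, and pass from $s'$ to $s$ as in (b). This yields
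$$\psi[\theta_2(s)](x,s)=(g_*\Delta(s)+o(1))N_n .\tag{16}$$

Assume $\Delta(s)\to\Delta_\infty$, and translate $(Y(s),s)$ to the origin. With $q=-w_r$, the limit of $\varphi[\theta_2(s)]/N_n$ solves
$$\varphi_t=\varphi_{xx}+f'(\Phi_q(x-c_*t))\varphi-g_*\Delta_\infty\qquad(t\le0).$$
It grows at most linearly and vanishes at the origin. The function $g_*\Delta_\infty\,\partial_q[\Phi_q(x-c(q)t)]$ has the same three properties, because $\Phi_q(0)=1$ for all $q>0$. By (F3) the two coincide.

Evaluate both at $(x,t)=(-c_*,-1)$ and use (10), where $u_t\to-c_*\Phi_q'(0)$. We get
$$\theta_2(s)-\theta_2(s-1)=-(\lambda\Delta(s)+o(1))N_n,\qquad\lambda=g_*\,c'(-w_r)/c_*>0 .\tag{17}$$
Together with (b), this gives
$$\Delta(s)-\Delta(s-1)=-\varepsilon(\lambda\Delta(s)+o(1))$$
for every late $s$. Iterating over $\lfloor\Lambda/\varepsilon\rfloor$ steps gives $|\Delta(s)|\le Ce^{-\lambda\Lambda/2}+o(1)$. Hence $\Delta(s)\to0$.

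Now (16) is $o(N_n)$, and the argument of (b) gives $Z[\theta_2(s)](x,s)=o(N_n)$ for $|x-Y(s)|\le4R$. It also gives (14) for $\theta_2$.

**(e) Behind the back.** Let $c_*s/4\le x\le Y(s)-4R$, and define $s'$ by $Y(s')=x+2R$. If $s'$ is late, argue as in (c), using $\theta_2$ and (d). If $\varepsilon(s-s')\to\infty$, argue as in (a), using $\theta_2$. In both cases $Z[\theta_2(s)](x,s)=o(N_n)$.

For $0\le x\le c_*s/4$, use the cylinder of radius $c_*s/8$ and height $s/2$. It lies between the two backs, so Lemma 1 gives $|Z[\theta_2(s)](x,s)|\le C_ne^{-\nu\varepsilon s/2}=o(N_n)$.

Finally, on $J_1(s)\cap J_2(s)$, (11) gives $|Z[\theta_1(s)]-Z[\theta_2(s)]|\le C|\Delta(s)|N_n=o(N_n)$. With (15), (d) and (e), this proves $N(s)=o(N_n)$. ∎

**Proof of Theorem 1(ii).** Fix a large $n$. By Proposition 8 and (12), $\theta_1$ and $\theta_2$ converge to a common limit $1/c$ as $t\to\infty$, at the rate $e^{-\varepsilon t/n}$. Therefore
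$$|(\partial_t+c\,\partial_x)(u,w)|\le C_ne^{-\varepsilon t/n}\qquad(x\ge0).$$
Integrating along the lines $x-ct=\text{const}$ gives a profile $P$ with
$$\sup_{x\ge0}|(u,w)(x,t)-P(x-ct)|\le C_ne^{-\varepsilon t/n}.$$

Then $P(x-ct)$ is a bounded solution of (1). Since $X(t)-ct$ and $Y(t)-ct$ converge, the first component of $P$ is at most $-1-k$ outside a bounded interval. Lemma 1, applied to $P-(u_r,w_r)$ on arbitrarily large cylinders, shows that $P(\pm\infty)=(u_r,w_r)$.

As $n\to\infty$, we have $c\to c_*$ and the orbit of $P$ approaches $\Gamma$. From the back forward, this follows from Proposition 7 and (4). Behind the back, it follows from Lemma 2 with $q(0)=-w_r$. By (F5), $c=c_\varepsilon$ and $P$ is a translate of $P_\varepsilon$.

The same argument applies on $x\le0$. So (ii) holds with $\delta=1/n$ for large $n$, which proves Theorem 1. ∎

## 5. Proof of Theorem 2

Take a sequence of solutions with $\varepsilon\to0$, $h\to\infty$ and initial errors tending to zero. It suffices to prove the conclusion for large $n$.

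The shape of $P_\varepsilon$ is given by Proposition 7 and the end of Section 4. In particular, every local limit at bounded times has constant $w$, and is a front, a back, or a constant state on one of the arcs of $\Gamma$. This replaces the convergence to $U$ in Section 3 and starts the inductions of Steps 1 and 4. Let $X,Y$ denote the front and back of the left pulse, and $\tilde X,\tilde Y$ those of the right pulse.

**The fronts meet.** Put $G=\min(h,\varepsilon^{-1/2})\to\infty$. Define $X(t)$ for $t\in[j,j+1]$ as in Step 1, taking the supremum only over $x\le(X(j)+\tilde X(j))/2$ (initially, over $x\le0$). Define $\tilde X$ symmetrically.

Step 1 uses only cylinders of bounded radius ahead of a front. It therefore applies to both fronts up to the first integer time $t_c$ at which $\tilde X-X<G$. Let $x_c$ be the midpoint at that time.

At time $t_c$ we have $w=w_r+o(1)$ in the gap and within bounded distance of it. This persists for a further time $O(G)$, since $\varepsilon G\to0$. Apply Lemma 3 with speed $c_*/2$, starting from an interval behind each front. After a fixed delay, $u\ge3/2$ in two cones that close the gap.

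Outside $[X(t_c)-L,\tilde X(t_c)+L]$, let $\tau(x)$ be the first time $t\ge0$ at which $x$ is at least $L$ behind a front. Continue $\tau$ into this interval with slopes $\pm2/c_*$, and add a large constant. Then $\tau$ is uniformly Lipschitz. Put $\mathcal P=\{t\ge\tau(x)\}$ and define the age by
$$\alpha(x,t)=\varepsilon(t-\tau(x))+\varepsilon(|x|-h)_+/c_* .$$
Property (P) holds between the initial backs, at unbounded distance from them. Hence Lemma 5 holds there too.

**The backs meet.** Define $Y$ as in Step 4, restricted to $x\le x_c$, and define $\tilde Y$ symmetrically. In the definition of $\ell$, continue $X$ with speed $c_*$ after $t_c$. Fix a small $\rho>0$ and let $t_1=t_c+(D-\rho)/\varepsilon$.

Initially $\ell=D+o(1)$. While the backs are at distance of order $1/\varepsilon$ or more from $x_c$, the age of each back is its $\ell+o(1)$, and no point between them is older than both, up to $o(1)$. So Step 4 applies, and (8) keeps $\ell=D+o(1)$ up to time $t_1$. At that time both backs are at distance $(c_*\rho+o(1))/\varepsilon$ from $x_c$.

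Each $x$ with $|x-x_c|\le3\rho/\varepsilon$ lies between the backs, with age $D+O(\rho)$, at some time $t_1-O(\rho/\varepsilon)$. By Lemma 5(a),
$$|w+w_r|\le C\rho+o(1)\qquad\text{for }|x-x_c|\le3\rho/\varepsilon,\quad|t-t_1|\le3\rho/\varepsilon .$$
For small $\rho$, Lemma 3 therefore applies in this box with speed $c_*/2$, starting from an interval behind each back. It gives $u\le-3/2$ in two cones that close the remaining gap by the time $t_1+(2\rho+o(1))/\varepsilon$.

**Return to rest.** Define $\sigma$ from the backs exactly as $\tau$ was defined from the fronts, with $t_1$ in place of $t_c$. The hypotheses of Lemma 6 hold: by the initial data in the initial tails, by Step 4 along the backs, and by the preceding paragraph in the gap.

So $u\le-1-k$ on $\{t\ge\sigma(x)\}$. For each $n$ the function $\sigma$ is bounded, so eventually $u\le-1-k$ on all of $\mathbb R$. Lemma 1 with $R=\infty$ gives exponential convergence to rest. ∎

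## 6. Proof of Theorem 3

**Averaging.** We use the substitution of [CCHMP]. Let $v=u-J$ and
$$m=\chi^2\big[\tfrac12(A^2+B^2)+AB\cos\eta t\big],$$
with $A,B$ evaluated at $x/d$. Then $0\le m\le E^2/2$, and
$$v_t=v_{xx}+f(v)-mv-w+\big(J+J_{xx}-\tfrac13J^3\big)+(m-J^2)\,v-Jv^2 .$$
The coefficients of the last three terms are finite sums of functions $b(x,t)e^{i\omega't}$, with $|\omega'|\ge\omega-\eta$ and with $b,b_t$ bounded. They tend weakly to zero as $\omega\to\infty$, also after arbitrary translations in $x$.

Large rectangles are invariant for $(v,w)$. So $v$ is bounded and equicontinuous on $\mathbb R\times[0,T]$, uniformly in $\omega$ and $\varepsilon$, and $w=w_r+O(\varepsilon)$ there. Let $V$ solve
$$V_t=V_{xx}+f(V)-mV-w_r,\qquad V(\cdot,0)=u_r .$$
Let $\varepsilon\to0$ and $\omega\to\infty$. Along any sequence of spatial translations, subsequential limits of $v$ and $V$ solve the same Cauchy problem. Hence $v\to V$ uniformly on $\mathbb R\times[0,T]$.

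At time $T$ we have $u=v$, $w\in C_b^1$ and $V(\pm\infty,T)=u_r$. By Theorem 1, it remains to show that $V(\cdot,T)$ is subthreshold in case (a) and superthreshold in case (b).

Put $v_c=-(3|w_r|/2)^{1/3}\in(-1,0)$ and $m_*=1-v_c^2=E_*^2/2$. Then
$$f(v)-m_*v-w_r=-\tfrac13(v-v_c)^2(v+2v_c).\tag{18}$$

**(a)** Here $m\le m_*$. By (18), the constant $v_c$ is a supersolution, so $V\le v_c$. Also $f(v_c)-w_r=m_*v_c<0$, so $v_c<h_0(w_r)$. By comparison with spatially constant solutions, $V(\cdot,T)$ is subthreshold.

**(b)** Choose $y$ with $|A(y)|+|B(y)|>E_*$. There is $m_1>m_*$, independent of $\eta$, such that $m(dy,t)\ge m_1$ on a subinterval of $[0,2\pi/\eta]$ of length proportional to $1/\eta$. Consider
$$\bar V'=f(\bar V)-m(dy,t)\bar V-w_r,\qquad\bar V(0)=u_r ,$$
which does not depend on $d$. Since $m\ge0$, we have $\bar V\ge u_r$.

By (18), $f(v)-m_1v-w_r$ has a positive lower bound on $[u_r,0]$. So for small $\eta$, $\bar V$ reaches $0$ by the end of that subinterval. It then stays nonnegative, because $w_r<0$.

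As $d\to\infty$, $V(dy+x,T)\to\bar V(T)\ge0>h_0(w_r)$ locally uniformly in $x$. By (F1b), $V(\cdot,T)$ is superthreshold for large $d$. ∎
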